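\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Convention}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\tC}{\widetilde{\mathcal C}}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathbb L}
\newcommand{\tB}{\widetilde B}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\mathfrak d}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ol}{\overline}

\title{Exchange matrices of maximal commuting families}
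\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kashiwara and Kim attached an explicit exchange matrix to every maximal commuting family of $\mathbf i$-boxes and realized its exchange relations by short exact sequences. We remove the restriction to $\mathbf i$-boxes. Over quantum affine algebras, and over quiver Hecke algebras of any symmetrizable type, every commuting family of prime real simple modules with affinizations extends to a family of the largest possible size. Every such family has an explicit exchange matrix and exchange sequences, and it can be mutated indefinitely. The family is not assumed to be reachable from a known seed. For quiver Hecke algebras we also show that an algebraically independent commuting family of this size, whose members have affinizations, automatically consists of real modules.
\end{abstract}

\maketitle
\tableofcontents

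\section{Introduction}

Hernandez and Leclerc \cite{HL} proposed to study a cluster algebra through a monoidal category whose Grothendieck ring it is. In such a \emph{monoidal categorification}, a cluster comes from a family of simple modules all of whose tensor products are simple, and an exchange relation comes from a short exact sequence. The main examples are the categories $\cC_w$ of modules over symmetric quiver Hecke algebras \cite{KKKO18} and the categories $\cC_{\mathfrak g}^{[a,b]}$ of modules over quantum affine algebras \cite{KKOP24a}. Both are generated by a sequence of cuspidal modules $S_1,\dots,S_l$, and the Grothendieck ring $K$ is the polynomial ring in their classes.

Kashiwara and Kim \cite{KK} study the determinantial modules attached to $\mathbf i$-boxes. They show that a maximal commuting family $\F$ of $\mathbf i$-boxes has $l$ members, and they write down a matrix $\tB(\F)$. Their main theorem says that $\F$ and $\tB(\F)$ form a seed of $K$. It also says that each exchange relation of this seed is realized by a short exact sequence, in which the new module is real and commutes with the rest of the family. The theorem holds for non-symmetric quiver Hecke algebras as well. There it cannot be iterated, because the new module is not known to have an affinization. Other descriptions of $\tB(\F)$ are given in \cite{Co,CQW}.

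There are only finitely many $\mathbf i$-boxes, while there are usually infinitely many prime real simple modules. In this paper we prove the theorem for maximal commuting families of such modules.

\medskip
We now describe the results. In Section~\ref{sec:reg} we single out a consequence of having an affinization, and we call the real simple modules with this property \emph{regular}. Every real simple module with an affinization is regular. Hence, for symmetric quiver Hecke algebras and for quantum affine algebras, regular just means real. Theorem~\ref{thm:main} states the following.
\begin{enumerate}
\item Every maximal commuting family $\F=\{M_i\}$ of prime regular modules has exactly $l$ members.
\item If $M_k$ does not commute with all simple modules, then $\F\setminus\{M_k\}$ has exactly one other completion, by a module $M_k'$, and there is a non-split exact sequence
\[
0\to\bigotimes_{b_{ik}>0}M_i^{\otimes b_{ik}}\to M_k\otimes M_k'\to\bigotimes_{b_{ik}<0}M_i^{\otimes(-b_{ik})}\to0 .
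\]
\item The matrix $\tB(\F)=(b_{ik})$ is skew-symmetrizable and changes by matrix mutation when $M_k$ is replaced with $M_k'$. The ring $K$ is the upper cluster algebra of $(\F,\tB(\F))$.
\item For $\cC_w$, the $k$-th column of $\tB(\F)$ is the primitive integer vector on the ray through $-(G^{\mathsf t}TG)^{-1}e_k$. Here $G$ records the cuspidal decompositions of the $M_i$, and $T$ is a triangular matrix of inner products of roots.
\end{enumerate}
For $\mathbf i$-boxes, $\tB(\F)$ is the matrix of \cite{KK}.

For families of full size, reality need not be assumed. Theorem~\ref{thm:real} says that $l$ algebraically independent, pairwise commuting simple modules in $\cC_w$ are all real, provided that they have affinizations. This proviso always holds in the symmetric case. The statement is a monoidal counterpart of a conjecture of Cerulli Irelli, Labardini-Fragoso and Schr\"oer \cite{CLS} on component clusters.

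A general family is not known to be connected to the $\mathbf i$-boxes by mutations, so we cannot argue by induction on mutations. Instead, a regular module $U$ defines a grading of $K[U^{-1}]$. Taking highest components carries a known family to one that contains the factors of $U$. The exchange relations then follow from the factoriality of $K$. In the non-symmetric case, the rigidity of the localization of $\cC_w$ shows that the new modules are again regular.

\medskip
Taking highest components is a form of Bongartz completion \cite{AIR} and of Qin's freezing operator \cite{Qin}. The use of factoriality follows \cite{GLS}. The Laurent property of commuting families was studied in \cite{KK19,KKOP24b}. Linear equations of the form \eqref{eq:B} appear in \cite{GY,KKOP24a,KK}, and (4) should be compared with Contu's formula \cite{Co}. The closest work is that of Sakamoto \cite{Sa}, who develops a monoidal analogue of cluster-tilting theory for symmetric quiver Hecke algebras. We claim no priority for (1)--(3) where every simple module has an affinization. Our contribution is the theorem for arbitrary families in all symmetrizable types, together with Theorem~\ref{thm:real}. Restricted to the mutation class of the $\mathbf i$-boxes, our theorem shows that $\cC_w$ is a monoidal categorification in the non-symmetric case. This statement is left open in \cite{KK} and is also discussed in \cite{Po}.

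We do not prove that all maximal commuting families lie in a single mutation class, which is the reachability conjecture. In the non-symmetric case we do not prove that every real simple module is regular, nor that $M_k'$ has an affinization. Among the quiver Hecke categories of \cite{KK} we treat $\cC_w$ itself, and not its subcategories attached to subintervals.

Section~\ref{sec:cat} collects known results. Section~\ref{sec:reg} introduces regular modules, and Section~\ref{sec:fam} completes a commuting family. The main theorem is proved in Section~\ref{sec:ex}, and Theorem~\ref{thm:real} in Section~\ref{sec:real}.

\begin{convention}
Grading shifts are ignored unless $q$ is mentioned. We write $M^m$ for $M^{\otimes m}$ and $M\nabla N$ for the head of $M\otimes N$. A simple module and its class in $K$ are denoted by the same letter, and juxtaposition is the product in $K$. Two simple modules \emph{commute} if their tensor product is simple. A \emph{commuting family} is a set of simple modules in which any two distinct members commute. A simple module $M\not\simeq\mathbf 1$ is \emph{prime} if it is not a tensor product of two modules different from $\mathbf 1$. For an integer vector $b$, we write $[b]_+$ for its positive part.
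\end{convention}

\section{Monoidal categories}\label{sec:cat}

\subsection{The two categories}
We use the notation of \cite[\S5.1]{KK}. The category $\cC$ is one of the following.
\begin{itemize}
\item[(QH)] $\cC=\cC_w$, for any quiver Hecke algebra of symmetrizable type over any field $\mathbf k$. We fix a reduced expression $w=s_{i_1}\cdots s_{i_l}$ and put $\beta_p=s_{i_1}\cdots s_{i_{p-1}}\alpha_{i_p}$.
\item[(QA)] $\cC=\cC_{\mathfrak g}^{\mathcal D,\widehat{\underline w}_0,[a,b]}$, where $\mathcal D$ arises from a Q-datum and $[a,b]$ is an interval with $l$ elements.
\end{itemize}
Let $S_1,\dots,S_l$ be the cuspidal modules. Then $K=K(\cC)=\Z[S_1,\dots,S_l]$ is a polynomial ring. It is graded by the weight $\wt$, and simple modules are homogeneous for this grading.

Each simple module $M$ is the head of $S_l^{a_l}\otimes\cdots\otimes S_1^{a_1}$ for a unique $\ba(M)=(a_p)\in\Z_{\ge0}^l$. Its class is $\prod S_p^{a_p}$ plus lexicographically smaller monomials \cite[Lemma 5.12]{KK}. More generally, $\ba(f)$ denotes the leading exponent of a nonzero rational function $f$.

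The tensor product is exact and $K$ is a domain. So tensoring with a nonzero module cannot decrease length, and the factors of a simple tensor product are simple.

\subsection{R-matrices}
A simple module is \emph{affreal} if it is real and has an affinization. In case (QA), and in case (QH) for symmetric quiver Hecke algebras, every real simple module is affreal. If $U$ is affreal and $N$ is simple, the R-matrices give integers $\La(U,N)$ and $\La(N,U)$, whose half-sum is $\de(U,N)$. We use the following facts. See \cite{KKKO15} and \cite[\S3.2, \S4.1]{KKKO18} for symmetric algebras, \cite{KP}, \cite[\S3]{KKOP21} and \cite{KKOP24b} for general ones, and \cite[\S4]{KKOP20} for (QA).

\begin{proposition}\label{prop:R}
Let $U$ be affreal and let $N,X,Y$ be simple.
\begin{enumerate}
\item[(i)] All powers of $U$ are simple, and $U\nabla N$ and $N\nabla U$ are simple.
\item[(ii)] We have $\de(U,N)\ge0$. The conditions $\de(U,N)=0$, $U\nabla N\simeq N\nabla U$, and $U$ commutes with $N$ are equivalent.
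\item[(iii)] A composition factor $L$ of $X\otimes Y$ satisfies $\La(U,L)\le\La(U,X)+\La(U,Y)$ and $\La(L,U)\le\La(X,U)+\La(Y,U)$.
\item[(iv)] We have $\La(U,U\nabla N)=\La(U,N)$. All other composition factors $L$ of $U\otimes N$, counted with multiplicity, have $\La(U,L)<\La(U,N)$. The same holds for $\La(\cdot,U)$ and $N\nabla U$.
\item[(v)] If $X$ is affreal and commutes with $U$, then $\La(U,X\nabla Y)=\La(U,X)+\La(U,Y)$ and $\La(Y\nabla X,U)=\La(Y,U)+\La(X,U)$.
\end{enumerate}
\end{proposition}

A monomial in a commuting family of affreal modules is affreal. It is simple and real by (ii) and (iii). In case (QH) an affinization is obtained by extending the given ones to a common ring $\mathbf k[z]$ and convolving them over that ring.

For commuting simple modules $M,N$ we define an integer $\la(M,N)=-\la(N,M)$. In case (QH) it is given by $[N][M]=q^{\la(M,N)}[M][N]$ in the graded Grothendieck ring. In case (QA) we need it only when one of the modules is real, and we put $\la(M,N)=\La(M,N)$. In both cases $\la=\La$ when one of the modules is affreal.

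\subsection{Families of $\mathbf i$-boxes}\label{sub:box}
Let $\F$ be the family of modules attached to a maximal commuting family of $\mathbf i$-boxes. By \cite[Theorem 5.20]{KK} it is a commuting family of $l$ affreal modules, and their classes form a cluster of $K$. Hence $K$ lies in the Laurent polynomial ring in these classes, and the classes are irreducible \cite[Theorem 1.3]{GLS}.

We also need the following nondegeneracy property:
\begin{equation}\label{eq:N}
\text{if } n\in\Z^{\F},\quad \sum_i n_i\wt(M_i)=0,\quad \sum_i\la(M_j,M_i)n_i=0\ \text{ for all }j,\quad\text{then } n=0 .
\end{equation}
It is shown in the proof of \cite[Proposition 5.16]{KK}. The rank condition needed there is \cite[Lemma 5.17]{KK} in case (QH) and \cite[Lemma 7.16]{KKOP24a} in case (QA).

\subsection{The Poisson bracket and duals}
In this subsection we assume (QH). The formula $\{f,f'\}=(f'f-ff')/(q-1)|_{q=1}$ makes $K$ a Poisson algebra, and $\{M,N\}=\la(M,N)MN$ for commuting simple modules.

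Let $T=(t_{pr})$ be the upper triangular $l\times l$ matrix with
\[
t_{pp}=(\beta_p,\beta_p)/2,\qquad t_{pr}=(\beta_p,\beta_r)\quad(p<r),
\]
and put $\la_0(\ba,\ba')=\ba^{\mathsf t}(T-T^{\mathsf t})\ba'$.

\begin{lemma}\label{lem:T}
\begin{enumerate}
\item[(i)] If $f,f'\ne0$ and $\{f,f'\}=cff'$ with $c$ constant, then $c=\la_0(\ba(f),\ba(f'))$.
\item[(ii)] If $\sum n_p\beta_p=0$, then $\la_0(\ba,\bn)=2\,\ba^{\mathsf t}T\bn$. In particular, such a vector $\bn$ vanishes if $\la_0(\cdot,\bn)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $r>p$ the pair $(S_r,S_p)$ is unmixed. So its R-matrix has degree $-(\beta_r,\beta_p)$ and image $S_r\nabla S_p$. Hence $\{S_r,S_p\}=-(\beta_r,\beta_p)S_rS_p$ plus smaller monomials, and (i) follows by comparing leading terms. For (ii), note that $T+T^{\mathsf t}$ is the Gram matrix of the $\beta_p$ and that $T$ is invertible.
\end{proof}

The determinantial modules $C_i=M(w\La_i,\La_i)$ commute with all simple modules of $\cC$. Inverting them gives an abelian monoidal category $\tC$ and an exact monoidal functor $\cC\to\tC$ \cite{KKOP21}. The simple objects of $\tC$ are the $N\otimes C^{-1}$, with $N$ simple in $\cC$ and $C$ a monomial in the $C_i$. They are absolutely simple, and $K(\tC)=K[C_i^{-1}]$.

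The category $\tC$ is rigid \cite{KKOP23}. We name the duals so that
\[
\Hom(N\otimes X,L)=\Hom(N,L\otimes X^*),\qquad \Hom(X\otimes N,L)=\Hom(N,{}^*X\otimes L).
\]
The functor $X\mapsto X^*$ induces an automorphism $\eta$ of $K(\tC)$, and $X\mapsto{}^*X$ induces $\eta^{-1}$. Duality reverses tensor products and inverts $q$, so $\eta$ preserves the bracket.

\section{Regular modules}\label{sec:reg}

\begin{definition}\label{def:reg}
A simple module $U$ is \emph{regular} if all its powers are simple and the following hold for every simple $N$ and all large $m$.
\begin{enumerate}
\item[(a)] Every composition factor of $U^m\otimes N$ commutes with all powers of $U$.
\item[(b)] On the list of these factors, taken with multiplicity, $\la(U,\cdot)$ attains its maximum only once, at a quotient of $U^m\otimes N$. It attains its minimum only once, at a quotient of $N\otimes U^m$.
\end{enumerate}
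\end{definition}

A simple object $U$ with simple powers is called \emph{bounded} if, for each simple $N$, the lengths of the $U^m\otimes N$ are bounded. These lengths do not decrease with $m$, so boundedness is equivalent to (a).

\begin{proposition}\label{prop:aff}
Affreal modules are regular.
\end{proposition}
\begin{proof}
Suppose $\de(U,N)>0$. A composition factor $L$ of $U\otimes N$ differs from at least one of $U\nabla N$ and $N\nabla U$. So $\de(U,L)<\de(U,N)$ by Proposition~\ref{prop:R}(iv), and (a) follows.

By the same statement and induction on $m$, the quotient $U\nabla(U\nabla\cdots(U\nabla N))$ is the only factor of $U^m\otimes N$ at which $\La(U,\cdot)$ is maximal. The minimum is treated in the same way, using $\la(U,L)=-\La(L,U)$.
\end{proof}

The next lemma replaces an argument of \cite{KKKO15} by one that needs no R-matrix.

\begin{lemma}\label{lem:head}
Let $U$ be bounded, $N$ simple and $m\ge1$. Then $U^m\otimes N$ and $N\otimes U^m$ have simple heads and simple socles. Each of the two heads determines $N$.
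\end{lemma}
\begin{proof}
In case (QA) this is proved in \cite{KKKO15}. In case (QH) we prove it for bounded objects of $\tC$, which suffices. A non-simple head or socle stays non-simple when we tensor with more copies of $U$. So we may assume that $Z=U^m$ commutes with all composition factors of $Z\otimes N$.

Let $f\colon Z\otimes N\to L_2$ and $g\colon L_1\to N\otimes Z$ be nonzero, with $L_1$ and $L_2$ simple. Consider the composite
\[
Z\otimes L_1\xrightarrow{Z\otimes g}Z\otimes N\otimes Z\xrightarrow{f\otimes Z}L_2\otimes Z .
\]
By adjunction it corresponds to a composite $L_1\otimes{}^*Z\to N\to{}^*Z\otimes L_2$ of nonzero morphisms. It is nonzero because $N$ is simple. Its source and target are simple, so $L_1\simeq L_2$.

Thus all simple quotients of $Z\otimes N$ and all simple subobjects of $N\otimes Z$ are isomorphic to a single object $L$. The composite defines a pairing of $\Hom(Z\otimes N,L)$ with $\Hom(L,N\otimes Z)$. This pairing has values in a line and has no zero divisors, so both spaces are lines. Hence the head of $Z\otimes N$ and the socle of $N\otimes Z$ are simple. The other two cases are symmetric.

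Now let $m$ be arbitrary and $L=U^m\nabla N$. Then $N$ embeds in $({}^*U)^m\otimes L$. Since ${}^*U$ is bounded, $N$ is the socle of this object. The other head is treated likewise.
\end{proof}

Let $U$ be regular. By (a), the ring $K[U^{-1}]$ has the basis
\[
\B_U=\{LU^{-m}\mid m\ge0,\ L\text{ simple and commuting with all powers of }U\}.
\]
Giving $LU^{-m}$ the degree $\la(U,L)$ defines a ring grading, which we call the \emph{$U$-grading}. In case (QH) it is the eigenspace decomposition of the derivation $U^{-1}\{U,\cdot\}$, and so it is also a grading for the bracket. In case (QA) it is a ring grading by Proposition~\ref{prop:R}(ii) and (iii).

Write $\ol f$ for the highest component of $f\ne0$. Then $\ol{ff'}=\ol f\;\ol{f'}$. By (b) and Lemma~\ref{lem:head},
\begin{equation}\label{eq:top}
N\mapsto\ol N\ \text{ is an injection from the set of simple modules to }\B_U,
\end{equation}
and $U^m\ol N=U^m\nabla N$ for large $m$. The lowest components also define an injection.

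The following lemma is modelled on \cite[\S4.1]{KKKO18}.

\begin{lemma}\label{lem:div}
Let $U$ be regular.
\begin{enumerate}
\item[(i)] A simple module commutes with $U$ if and only if it is homogeneous for the $U$-grading. It then lies in $\B_U$.
\item[(ii)] A homogeneous element of $K$ is a linear combination of simple modules that commute with $U$.
\item[(iii)] Every element of $K\cap\B_U$ is the class of a simple module.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A module commuting with $U$ is an eigenvector of the derivation in case (QH). In case (QA) it commutes with all powers of $U$. Conversely, if $N$ is homogeneous, then $U^m\otimes N$ is simple for large $m$ by (b), and hence for all $m$.

(ii) Let $f=\sum c_NN$ be homogeneous, with all $c_N\ne0$. By \eqref{eq:top} the highest components of the $N$ cannot cancel, and neither can the lowest ones. So every $N$ is homogeneous.

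(iii) By (i) and (ii), such an element is a linear combination of simple modules that lie in the basis $\B_U$. So it is one of them.
\end{proof}

\section{Complete families}\label{sec:fam}

\subsection{Laurent monoids}
Let $\M$ be a finitely generated monoid of simple modules under $\otimes$. Its classes generate a subgroup $\LL$ of the multiplicative group of the fraction field of $K$. The elements of $\LL$ are linearly independent. We write them as $x^g$, and use additive notation for $g$.

We call $\M$ a \emph{Laurent monoid} if $K\subset\Z[\LL]$. In that case $\LL\simeq\Z^l$. Let $Z$ be the product of the generators of $\M$. For every $g$ we have $Z^mx^g\in\M$ for large $m$. This has three consequences.
\begin{itemize}
\item The coefficients of a simple module $N$ in $\Z[\LL]$ are the multiplicities in $Z^m\otimes N$ for large $m$. So they are nonnegative.
\item The simple modules whose classes lie in $\LL$ are closed under $\otimes$.
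\item These modules are bounded, because the sum of the coefficients of $N$ bounds the lengths in question.
\end{itemize}
The function $\la$ extends to a skew-symmetric bilinear form on $\LL$. For regular $U\in\LL$, the $U$-degree of $x^g$ is $\la(U,g)$. In case (QH) we have $\{x^g,x^{g'}\}=\la(g,g')x^{g+g'}$.

\begin{definition}
A family $\F=\{M_1,\dots,M_l\}$ of simple modules is \emph{complete} if the classes $x_i$ of the $M_i$ are distinct irreducible elements of $K$, all monomials in $\F$ are regular simple modules, and $K\subset\Z[x_1^{\pm1},\dots,x_l^{\pm1}]$.
\end{definition}

Members of a complete family are prime. The families of \S\ref{sub:box} are complete.

\begin{proposition}\label{prop:sat}
Let $\M$ be a Laurent monoid, and assume that all simple modules in $\LL$ are regular. Then these modules are exactly the monomials in a complete family. The classes of its members remain irreducible in $K\otimes\C$.
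\end{proposition}
\begin{proof}
We have $\LL\subset\B_Z$. By Lemma~\ref{lem:div}(iii), every element of $\LL\cap K$ is simple. The irreducible factors of $Z$ in $K$ are units of $\Z[\LL]$, so up to sign they lie in $\LL$. They generate $\LL$, and they do so freely because $K$ is factorial. Hence there are $l$ of them, and $\LL\cap K$ is the set of their monomials.

A factor of one of them in $K\otimes\C$ is likewise a scalar multiple of an element of $\LL\cap K$. This gives the last assertion.
\end{proof}

\subsection{A criterion for regularity}
Let $\M$ be a Laurent monoid and $N$ a simple module. Choose $W,Y\in\M$ such that $Y$ is a quotient of $N\otimes W$, and put $h(N)=Y/W\in\LL$. Such a pair exists, with $W=Z^m$ and $m$ large. The ratio does not depend on the choice, because $N\otimes Z^m$ has a simple head. The monomial $h(N)$ occurs in the expansion of $N$.

\begin{proposition}\label{prop:crit}
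Let $\M$ be a Laurent monoid and let $U,B\in\M$, with $U$ regular. In case {\rm(QH)} assume the following.
\begin{itemize}
\item[$(*)$] For every simple $X$ commuting with $U$, the monomial $h(X)$ has coefficient $1$ in $X$, and it is the only monomial of $X$ at which $\la(\cdot,B)$ is maximal.
\end{itemize}
Then every simple module $V\in\LL$ is regular.
\end{proposition}

\begin{proof}
In case (QA) the module $V$ is real, and we are done. Assume (QH). Each $C_i$ commutes with $Z^m$, so it lies in $\LL$. We add $V$ and the $C_i$ to the generators of $\M$.

\smallskip\noindent\emph{Step 1.}
Let $N$ be simple. For large $m$, the head $X$ of $N\otimes U^m$ is the part of $NU^m$ on which $\la(\cdot,U)$ is maximal. Moreover $h(N)=h(X)U^{-m}$. By $(*)$, the monomial $h(N)$ has coefficient $1$ in $N$, and it is the only monomial of $N$ at which the pair $(\la(\cdot,U),\la(\cdot,B))$ is lexicographically maximal. The same holds for the simple objects of $\tC$.

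For $W\in\M$, evaluation gives an epimorphism $W^*\otimes W\to\mathbf 1$, so $h(W^*)=W^{-1}$. Put
\[
F_W=W\,\eta(W)\in\Z[\LL].
\]
It has nonnegative coefficients and constant term $1$, and $F_{WW'}=F_WF_{W'}$. Let $\Sigma$ be the finite set of nonzero exponents of the $F_W$, where $W$ runs over the generators. For $Z_1=U^sB$ with $s$ large, we have $\la(n,Z_1)<0$ for all $n\in\Sigma$.

\smallskip\noindent\emph{Step 2. If $W\in\M$ and $\la(\cdot,W)\le0$ on $\Sigma$, then $\la(n,W)<0$ for every nonzero exponent $n$ of $F_W$.}

Let $E$ and $H$ be the highest components of $F_W$ and of $\eta(Z_1)$ for the grading by $\la(\cdot,W)$. Since $\eta$ preserves the bracket, taking highest components gives
\[
\{W^{-1}E,H\}=\la(W,Z_1)\,W^{-1}EH .
\]
All monomials of $H$ have the same degree as $Z_1^{-1}$. So $\{W^{-1},H\}=\la(W,Z_1)W^{-1}H$, and therefore $\{E,H\}=0$.

Suppose $E\ne1$. Choose a nonzero exponent $n$ of $E$ for which $\la(n,Z_1)$ is maximal. The coefficient of $x^nZ_1^{-1}$ in $\{E,H\}$ is then a nonzero multiple of $\la(n,Z_1)$, which is negative. This is a contradiction, so $E=1$.

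\smallskip\noindent\emph{Step 3. We have $\la(\cdot,V)\le0$ on $\Sigma$.}

Put $Z_2=Z_1^sZ$, with $s$ so large that $\la(\cdot,Z_2)<0$ on $\Sigma$. If the claim fails, there are positive integers $a,b$ such that $W=Z_2^aV^b$ satisfies $\la(\cdot,W)\le0$ on $\Sigma$, with equality at some $n\in\Sigma$. Every generator divides $W$. By positivity, $n$ is an exponent of $F_W$. This contradicts Step 2.

\smallskip\noindent\emph{Step 4.}
Grade $\Z[\LL]$ by $\la(\cdot,V)$. By Steps 2 and 3, the highest component of $\eta(V)$ is $V^{-1}$. We claim that the lowest component of $\eta^{-1}(V)$ is also $V^{-1}$.

Extend $\eta$ to the fraction field. By Step 3, the highest component of $\eta(x^g)$ is $x^{-g}E_g$. Here $E_g$ has degree $0$ and is a ratio of polynomials whose leading term for $\la(\cdot,Z_1)$ is $1$. The elements $x^{-g}E_g$ have distinct leading terms, so they are linearly independent. Write $\eta^{-1}(V)=\sum c_gx^g$ and apply $\eta$. We get
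\[
V=\sum c_g\,x^{-g}E_g ,
\]
where the sum runs over the exponents $g$ of lowest degree. For $x^g=V^{-1}$ we have $E_g=1$, so that $x^{-g}E_g=V$. The claim follows from linear independence.

\smallskip\noindent\emph{Step 5.}
The module $V$ is bounded, so (a) of Definition~\ref{def:reg} holds. Let $m$ be large and $L=N\nabla V^m$. Every composition factor of $N\otimes V^m$ commutes with $V$ and is therefore homogeneous. By adjunction $N$ embeds in $L\otimes(V^*)^m$. Hence, coefficientwise in $\Z[\LL]$,
\[
L\ \le\ NV^m\ \le\ L\,(V\eta(V))^m .
\]
By Step 4, $L$ is the highest component of $NV^m$ for $\la(\cdot,V)$. In the same way, the embedding of $N$ in $({}^*V)^m\otimes(V^m\nabla N)$ shows that $V^m\nabla N$ is the lowest component. Since $\la(\cdot,V)=-\la(V,\cdot)$, this is (b).
\end{proof}

\subsection{Completion}
Fix a complete family $\F_0$ and a regular module $U$. Bars denote highest components for the $U$-grading. Choose $m$ so that $U^m\ol M$ is simple for all $M\in\F_0$.

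\begin{lemma}\label{lem:bong}
The module $U$ and the modules $U^m\ol M$ $(M\in\F_0)$ generate a Laurent monoid $\M$. For monomials $N,N'$ in $\F_0$ we have $\la(\ol N,\ol{N'})=\la(N,N')$.
\end{lemma}
\begin{proof}
A monomial in these generators has class $U^r\ol N$, for a monomial $N$ in $\F_0$. This class lies in $\B_U$, so the monomial is simple.

Let $X$ be a simple module commuting with $U$, and let $Z_0$ be the product of $\F_0$. For large $n$ we have $XZ_0^n=\sum_jY_j$, where the $Y_j$ are monomials in $\F_0$. The highest components cannot cancel, so
\begin{equation}\label{eq:face}
X\,\ol{Z_0}^{\,n}={\sum_j}'\,\ol{Y_j},
\end{equation}
where the sum runs over those $j$ for which $\ol{Y_j}$ has maximal degree. Thus $\B_U\subset\Z[\LL]$, and $\M$ is a Laurent monoid.

In case (QH), the last assertion follows by taking highest components in $\{N,N'\}=\la(N,N')NN'$. In case (QA), put $B=U^r\nabla N$ and $B'=U^r\nabla N'$ with $r$ large. Proposition~\ref{prop:R}(v) and (iv) give
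\[
\la(B,B')=\la(B,U^r)+\La(B,N')=\la(B,U^r)+\la(U^r,B')+\la(N,N').
\]
The assertion follows by bilinearity.
\end{proof}

\begin{proposition}\label{prop:comp}
There is a complete family $\F$ such that $U$, and all members of $\F_0$ that commute with $U$, are monomials in $\F$.
\end{proposition}
\begin{proof}
A member $M$ of $\F_0$ that commutes with $U$ satisfies $\ol M=M$, so it lies in $\LL$. By Propositions~\ref{prop:sat} and~\ref{prop:crit}, it suffices to verify $(*)$ for $\M$ with $B=U^r\ol{Z_0}$ and $r$ large.

Keep the notation of \eqref{eq:face}, and put $Y=X\nabla Z_0^n$. Since $Z_0$ is regular, $Y$ occurs once among the $Y_j$, and it is the only one at which $\la(\cdot,Z_0)$ is maximal.

Let $s$ be large. The module $U^s\otimes X\simeq X\otimes U^s$ is simple, so $U^s\otimes X\otimes Z_0^n$ has a simple head. This module maps onto $U^s\otimes Y$, and hence onto $U^s\ol Y$. It also maps onto $X\otimes(U^s\ol{Z_0}^{\,n})$. Therefore $h(X)=\ol Y/\ol{Z_0}^{\,n}$.

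In particular $\ol Y$ occurs in \eqref{eq:face}. By \eqref{eq:top} it occurs once. By Lemma~\ref{lem:bong} it is the only term at which $\la(\cdot,\ol{Z_0})$ is maximal. Since $\la(\cdot,U)$ is constant on the monomials of $X$, this proves $(*)$.
\end{proof}

\begin{lemma}\label{lem:nondeg}
Every complete family $\F$ satisfies \eqref{eq:N}.
\end{lemma}
\begin{proof}
Let $U$ be the product of $\F$, and let $\F_0$ be a family of $\mathbf i$-boxes. For a monomial $N$ in $\F_0$, the element $\ol N$ is a Laurent monomial in $\F$. So $N\mapsto\ol N$ defines a homomorphism between the two lattices. It preserves $\wt$, and it preserves $\la$ by Lemma~\ref{lem:bong}. By \eqref{eq:N} for $\F_0$ it is injective, so its image has finite index. Hence \eqref{eq:N} holds for $\F$.
\end{proof}

\section{Exchange matrices}\label{sec:ex}

\subsection{The main theorem}
We call a member of a family \emph{frozen} if it commutes with every simple module of $\cC$, and \emph{exchangeable} otherwise.

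\begin{theorem}\label{thm:main}
Assume {\rm(QH)} or {\rm(QA)}. Every commuting family of prime regular modules is contained in a maximal one. Let $\F$ be a maximal one.
\begin{enumerate}
\item[(i)] The family $\F$ is complete. In particular $\F=\{M_1,\dots,M_l\}$. A simple module that commutes with all the $M_i$ is a monomial in them.
\item[(ii)] Let $M_k$ be exchangeable. There is a unique primitive vector $b_k=(b_{ik})_i\in\Z^l$ such that, for some $d_k>0$,
\begin{equation}\label{eq:B}
\sum_i\wt(M_i)\,b_{ik}=0,\qquad \sum_i\la(M_j,M_i)\,b_{ik}=-2d_k\delta_{jk}\quad(1\le j\le l).
\end{equation}
There is a prime regular module $M_k'$ with a non-split exact sequence
\[
0\to\bigotimes_{b_{ik}>0}M_i^{\otimes b_{ik}}\to M_k\otimes M_k'\to\bigotimes_{b_{ik}<0}M_i^{\otimes(-b_{ik})}\to0 .
\]
If $M_k$ is affreal, then $\de(M_k,M_k')=d_k$.
\item[(iii)] The family $\mu_k\F=(\F\setminus\{M_k\})\cup\{M_k'\}$ is again maximal. A simple module that commutes with all $M_i$, $i\ne k$, is a monomial in $\F$ or in $\mu_k\F$.
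\item[(iv)] The matrix $\tB(\F)$ with columns $b_k$ is an exchange matrix with skew-symmetrizer $(d_k)$, and $\tB(\mu_k\F)=\mu_k\tB(\F)$. The ring $K$ is the upper cluster algebra of $(\F,\tB(\F))$, with the frozen variables not inverted.
\item[(v)] In case {\rm(QH)}, let $G$ be the matrix with columns $\ba(M_i)$. Then $G\in GL_l(\Z)$ and
\[
b_k=-d_k\,(G^{\mathsf t}TG)^{-1}e_k .
\]
\end{enumerate}
\end{theorem}

The proof rests on a description of the localization of $K$ at all but one of the members of a complete family $\F$. Fix $k$ and put
\[
U_k=\prod_{i\ne k}M_i,\qquad A_k=\Z[x_i^{\pm1}\mid i\ne k].
\]

\begin{proposition}\label{prop:facet}
One of the following holds.
\begin{enumerate}
\item[(a)] $K[U_k^{-1}]=A_k[x_k]$.
\item[(b)] The equations \eqref{eq:B} have a primitive solution $b_k$ with $d_k>0$, and $b_{kk}=0$. Put $P_k=x^{[b_k]_+}+x^{[-b_k]_+}$ and $x_k'=P_k/x_k$. Then $\B_{U_k}$ consists of the elements $ux_k^n$ and $ux_k'^{\,n}$, where $n\ge0$ and $u$ is a monomial of $A_k$.
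\end{enumerate}
\end{proposition}

\begin{proof}
Write $U=U_k$ and $A=A_k$. Let $\mathbb Y$ be the lattice of vectors $n$ of weight zero with $\la(e_i,n)=0$ for all $i\ne k$. By Lemma~\ref{lem:nondeg}, $\la(e_k,\cdot)$ is injective on $\mathbb Y$, so $\mathbb Y$ has rank at most one. For $n\in\mathbb Y$ we have $0=\la(n,n)=n_k\la(e_k,n)$, so $n_k=0$.

A simple module commuting with $U$ commutes with each $M_i$, $i\ne k$. So its exponents lie in one coset of $\mathbb Y$, and they all have the same $k$-th coordinate. It follows that
\[
K[U^{-1}]=\bigoplus_{n\in\Z}x_k^{-n}J_n,\qquad J_n=A\cap x_k^nK[U^{-1}],
\]
and each summand is spanned by a subset of $\B_U$. The monomials of $A$ permute this subset freely. So the ideal $J_n$ is a free $A$-module, and it has rank at most one. Thus a nonzero summand is generated by one element of $\B_U$. For $n\le0$ we have $J_n=A$. If $J_1=0$, we are in case (a).

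Suppose $J_1\ne0$, and let $L\in\B_U$ generate $x_k^{-1}J_1$. The ring $(A/J_1)\otimes\C$ embeds in $(K[U^{-1}]\otimes\C)/(x_k)$, which is a domain by Proposition~\ref{prop:sat}. So $x_kL$ is irreducible in $A\otimes\C$. It is a monomial times a polynomial in $x^b$, where $b$ generates $\mathbb Y$. Hence $\mathbb Y\ne0$, and this polynomial has degree one.

Choose the sign of $b$ so that $\la(e_k,b)<0$, and put $b_k=b$. The two terms of $L$ are its highest and lowest components for the $M_k$-grading. Since $M_k$ is regular, both coefficients are $1$. Thus $J_1=P_kA$.

Let $v\ge1$ be the multiplicity of the prime $x_k$ in $P_k$. Then $J_n=P_k^{\lceil n/v\rceil}A$ for $n\ge1$. The elements $x_k^{-n}P_k^{\lceil n/v\rceil}$ lie in $\B_U$, because a generator with positive coefficients is unique up to a monomial.

If $v\ge2$, then both $x_k^{-2}P_k$ and $x_k^{-1}P_k$ lie in $\B_U$. So for large $m$ the element $U^mx_k^{-2}P_k$ is a simple module that commutes with $M_k$. It is not homogeneous for the $M_k$-grading, which contradicts Lemma~\ref{lem:div}(i). Hence $v=1$, and (b) follows.
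\end{proof}

\subsection{Proof of the main theorem}
(i) Start from a family of $\mathbf i$-boxes. Apply Proposition~\ref{prop:comp} successively to finitely many prime regular modules that commute with each other. A prime monomial in a complete family is a member of it, so we obtain a complete family containing all these modules. Hence a commuting family of prime regular modules has at most $l$ members and lies in a complete family.

Let $N$ be a simple module that commutes with all members of a complete family, and let $Z$ be the product of the family. Then $N$ is homogeneous for the $Z$-grading. So $Z^m\otimes N$ is simple, and it is a monomial for large $m$. Thus $N$ is a Laurent monomial lying in $K$, that is, a monomial. It follows that the complete families are exactly the maximal ones.

\smallskip
Before continuing, we show that $M_k$ is exchangeable exactly in case (b) of Proposition~\ref{prop:facet}. In case (b), $M_k$ does not commute with the simple module $U_k^mx_k'$. Suppose we are in case (a). Then $\la(e_k,b_j)=0$ for every $j$ of type (b). So every $K[U_j^{-1}]$ is a graded subring for the $M_k$-grading. Since $K$ is factorial, $K=\bigcap_jK[U_j^{-1}]$, and so $K$ is graded too. By Lemma~\ref{lem:div}(ii), $K$ is spanned by simple modules that commute with $M_k$. Thus $M_k$ is frozen.

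\smallskip
(ii), (iii) The uniqueness of $b_k$ follows from Lemma~\ref{lem:nondeg}. The prime $x_k$ divides $P_k$ in $K[U_k^{-1}]$ and does not divide $U_k$, so $x_k'\in K$. By Lemma~\ref{lem:div}(iii), $x_k'$ is the class of a simple module $M_k'$, and all monomials in $\mu_k\F$ are simple. They form a Laurent monoid $\M'$, because $x_k=P_k/x_k'$.

The module $M_k\otimes M_k'$ has length two and a simple head, so it does not split. We have $\la(e_k,[-b_k]_+)-\la(e_k,[b_k]_+)=2d_k>0$. Since $M_k$ is regular, the head is $x^{[-b_k]_+}$. This gives the exact sequence. The formula for $\de$ follows from Proposition~\ref{prop:R}(iv).

Next we verify $(*)$ for $\M'$, with $U=U_k$ and $B=M_k'$. By Proposition~\ref{prop:facet}, a simple module commuting with $U_k$ is, up to a monomial of $A_k$, a power of $x_k'$ or of $x_k$. Only $X=M_k^n$ needs to be considered. Its expansion is $x_k'^{\,-n}P_k^n$. As $M_k$ is regular, the head of $M_k^n\otimes M_k'^{\,n}$ is $x^{n[-b_k]_+}$. So $h(X)=x_k'^{\,-n}x^{n[-b_k]_+}$. Finally $\{x^{b_k},x_k'\}=-2d_k\,x^{b_k}x_k'$ in case (QH), so $(*)$ holds.

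By Propositions~\ref{prop:crit} and~\ref{prop:sat}, the members of $\mu_k\F$ are monomials in a complete family with the same lattice. This family contains the $M_i$ with $i\ne k$. To see that it equals $\mu_k\F$, it remains to show that no $x_j$ with $j\ne k$ divides $x_k'$.

Suppose that $x_j$ divides $x_k'$, and hence $P_k$. If $b_{jk}\ne0$, then $x_j$ divides exactly one of the two monomials of $P_k$, which is impossible. If $b_{jk}=0$, then $P_k\in A_j\cap x_jK[U_j^{-1}]$. By Proposition~\ref{prop:facet}, $M_j$ is exchangeable and $P_j$ divides $P_k$ in $A_j$. Hence $b_j=\pm b_k$. This is impossible, since $\la(e_k,b_j)=0\ne\la(e_k,b_k)$.

So $\mu_k\F$ is complete. The last assertion of (iii) follows from Lemma~\ref{lem:div}(i) and Proposition~\ref{prop:facet}.

\smallskip
(iv) By \eqref{eq:B} we have $\la(b_j,b_k)=-2d_kb_{kj}$. Hence $d_kb_{kj}=-d_jb_{jk}$.

Let $E$ be the linear map that fixes $e_i$ for $i\ne k$ and sends $e_k$ to $-e_k+[-b_k]_+$. The weights and the form $\la$ of $\mu_k\F$ are the pull-backs under $E$ of those of $\F$. By \cite[\S3]{BZ}, we have $\mu_k\tB=E\tB E'$ for an integer matrix $E'$, and mutation preserves compatible pairs together with their skew-symmetrizers. Since $E^2=1$, the columns of $\mu_k\tB(\F)$ solve \eqref{eq:B} for $\mu_k\F$. They are primitive, because matrix mutation preserves the greatest common divisor of each column. The families $\F$ and $\mu_k\F$ have the same frozen members. So $\tB(\mu_k\F)=\mu_k\tB(\F)$.

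All seeds in the mutation class therefore come from complete families. In each of them, $K$ consists of Laurent polynomials, which are polynomial in the frozen variables by Proposition~\ref{prop:facet}(a). Conversely, let $f$ be such a Laurent polynomial for $\F$ and for all $\mu_k\F$. Its only possible poles are along the exchangeable $x_k$. But $x_k$ is coprime to all members of $\mu_k\F$, so there is no pole and $f\in K$.

\smallskip
(v) The map $\ba$ is injective on Laurent monomials in $\F$, because a simple module is determined by its leading exponent. It is surjective onto $\Z^l$, because each $S_p$ is a Laurent polynomial in $\F$. So $G\in GL_l(\Z)$. By Lemma~\ref{lem:T}, the equations \eqref{eq:B} give $G^{\mathsf t}TG\,b_k=-d_ke_k$.\qed

\begin{corollary}
For a maximal commuting family of $\mathbf i$-boxes, $\tB(\F)$ is the matrix of Kashiwara and Kim. Every cluster monomial of $K$ is the class of a regular simple module, and every exchange relation comes from a non-split short exact sequence.
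\end{corollary}
\begin{proof}
A frozen box commutes with every cuspidal module, so it is frozen in our sense by Lemma~\ref{lem:div}(ii). An exchangeable box does not commute with its mutation. The columns of the matrix of \cite{KK} solve \eqref{eq:B} by \cite[Proposition 5.16 and Theorem 5.20]{KK}, and each of them contains an entry $\pm1$. So the two matrices agree. The rest follows by iterating Theorem~\ref{thm:main}.
\end{proof}

\subsection{Example}
Take type $B_2$ with $(\alpha_1,\alpha_1)=2$, $(\alpha_2,\alpha_2)=4$ and $w=s_1s_2s_1s_2$. Mutate $\{S_1,S_2,C_1,C_2\}$ first at $S_2$ and then at $S_1$. The result is a family $\{V,V',C_1,C_2\}$ in which neither $V$ nor $V'$ comes from an $\mathbf i$-box. We have
\[
T=\begin{pmatrix}1&2&0&-2\\0&2&2&0\\0&0&1&2\\0&0&0&2\end{pmatrix},\qquad
G=\begin{pmatrix}1&2&1&0\\0&0&0&1\\0&0&1&0\\1&1&0&1\end{pmatrix}.
\]
Theorem~\ref{thm:main}(v) gives $b_V=(0,-1,1,0)$ with $d_V=1$, and $b_{V'}=(2,0,0,-1)$ with $d_{V'}=2$. The exact sequences are
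\[
0\to C_1\to V\otimes S_1\to V'\to0,\qquad 0\to V^{\otimes2}\to V'\otimes S_4\to C_2\to0 .
\]

\section{Families of full size}\label{sec:real}

A family with algebraically independent classes has at most $l$ members. We show that a commuting family attaining this bound has no imaginary member.

\begin{theorem}\label{thm:real}
Assume {\rm(QH)}. Let $M_1,\dots,M_l$ be simple modules that admit affinizations. Suppose that their classes are algebraically independent and that $M_i\otimes M_j$ is simple for $i\ne j$. Then every $M_i$ is real. In particular, if the $M_i$ are prime, they form a complete family and Theorem~\ref{thm:main} applies to them.
\end{theorem}

\begin{proof}
\emph{Step 1. The vectors $g_i=\ba(M_i)$ are linearly independent.}

Otherwise some nontrivial Laurent monomial $f$ in the $M_i$ has leading term $1$. By Lemma~\ref{lem:T}(i), $\{f,M_j\}=0$ for all $j$. The $M_j$ form a transcendence basis, so $\{f,K\}=0$. Then $f-1$ is nonzero, of weight zero and Poisson central, and its leading exponent is nonzero. This contradicts Lemma~\ref{lem:T}.

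\smallskip\noindent\emph{Step 2. Let $i\ne j$, and let $N$ and $N'$ be composition factors of $M_i^a$ and $M_j^b$. Then $\{N,N'\}=ab\,\la(M_i,M_j)NN'$.}

Let $r\colon M_i\otimes M_j\to M_j\otimes M_i$ be the isomorphism, which is unique up to a scalar. Composing $ab$ copies of $r$ gives an isomorphism
\[
\rho\colon M_i^a\otimes M_j^b\to M_j^b\otimes M_i^a .
\]
The map $r$ is the specialization of the renormalized R-matrix of an affinization of $M_i$ \cite{KP}. Before renormalization, this R-matrix is functorial and multiplicative in the other module. So $\rho$ maps $M_i^a\otimes Y$ onto $Y\otimes M_i^a$ for every submodule $Y\subset M_j^b$. Using an affinization of $M_j$ instead, we see that $\rho$ maps $X\otimes M_j^b$ onto $M_j^b\otimes X$ for every submodule $X\subset M_i^a$. Hence $\rho$ induces an isomorphism $N\otimes N'\to N'\otimes N$ of degree $ab\,\la(M_i,M_j)$, which proves the claim.

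\smallskip\noindent\emph{Step 3.}
Let $D_i$ be the set of vectors $\ba(N)-2g_i$, where $N$ runs over the composition factors of $M_i^2$. These vectors have weight zero. The factor $N_0$ with $\ba(N_0)=2g_i$ occurs once, so $M_i$ is real exactly when $D_i=\{0\}$. By Step 2 and Lemma~\ref{lem:T}(i),
\[
\la_0(g_j,D_i)=0,\qquad\la_0(D_j,D_i)=0\qquad(j\ne i).
\]
By Step 1 and Lemma~\ref{lem:T}(ii), $D_i$ lies on a line, and $\la_0(g_i,\bn)\ne0$ for every nonzero $\bn\in D_i$. In particular $\la_0(D_i,D_i)=0$.

Write $\bn\in D_i$ as $\sum c_jg_j$. If $M_j$ is not real, pair $\bn$ with a nonzero element of $D_j$. This gives $c_j=0$. So $D_i$ lies in the rational span of the $g_j$ for which $M_j$ is real.

\smallskip\noindent\emph{Step 4.}
The real $M_j$ are affreal. By Proposition~\ref{prop:comp} they are monomials in one complete family $\F$. Let $\mathcal G\subset\F$ be the set of their prime factors, and let $U$ be the product of $\mathcal G$.

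Suppose that $M_i$ is not real. By Step 2 and Lemma~\ref{lem:div}(i), every composition factor $N$ of $M_i^2$ commutes with the real $M_j$. Hence it commutes with all monomials in $\mathcal G$. The same is true of $M_i$.

Since $\ba(\F)$ is a basis of $\Z^l$, Step 3 gives a primitive Laurent monomial $y$ in $\mathcal G$ with $D_i\subset\Z\,\ba(y)$. A simple module is determined by its leading exponent. So each $N$ equals $N_0y^s$ for some $s\in\Z$, and
\[
M_i^2=N_0\,f(y)
\]
for a Laurent polynomial $f$ with at least two terms. Let $c\in\C^\times$ be a root of $f$.

The element $y-c$ is square-free in the factorial ring $K[U^{-1}]\otimes\C$. Indeed, it is irreducible in the Laurent polynomial ring of $\F$, so a repeated prime factor would have to be a member $x_k$ of $\F\setminus\mathcal G$. By Proposition~\ref{prop:facet}, a nonzero element of $A_k\otimes\C$ that is divisible by $x_k^2$ is divisible by $P_k^2$, and $y-c$ is not.

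Hence $y-c$ divides $M_i$. But $K[U^{-1}]\otimes\C$ is a free module over the Laurent polynomial ring in $\mathcal G$. A basis is given by representatives of the orbits of the Laurent monomials on $\B_U$, and $M_i$ can be taken as one of them. A basis element is not divisible by the non-unit $y-c$. This contradiction shows that $M_i$ is real.

The last assertion follows from Proposition~\ref{prop:aff} and Theorem~\ref{thm:main}(i).
\end{proof}

\begin{thebibliography}{KKOP24b}

\bibitem[AIR]{AIR} T. Adachi, O. Iyama and I. Reiten, \emph{$\tau$-tilting theory}, Compos. Math. \textbf{150} (2014).

\bibitem[BZ]{BZ} A. Berenstein and A. Zelevinsky, \emph{Quantum cluster algebras}, Adv. Math. \textbf{195} (2005).

\bibitem[CLS]{CLS} G. Cerulli Irelli, D. Labardini-Fragoso and J. Schr\"oer, \emph{Caldero--Chapoton algebras}, Trans. Amer. Math. Soc. \textbf{367} (2015).

\bibitem[Co]{Co} A. Contu, \emph{Solution of a problem in monoidal categorification by additive categorification}, arXiv:2404.18830.

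\bibitem[CQW]{CQW} A. Contu, F. Qin and Q. Wei, \emph{From $\mathbf i$-boxes to signed words}, arXiv:2507.06182.

\bibitem[GLS]{GLS} C. Geiss, B. Leclerc and J. Schr\"oer, \emph{Factorial cluster algebras}, Doc. Math. \textbf{18} (2013).

\bibitem[GY]{GY} K. Goodearl and M. Yakimov, \emph{Quantum cluster algebra structures on quantum nilpotent algebras}, Mem. Amer. Math. Soc. \textbf{247} (2017).

\bibitem[HL]{HL} D. Hernandez and B. Leclerc, \emph{Cluster algebras and quantum affine algebras}, Duke Math. J. \textbf{154} (2010).

\bibitem[KKKO15]{KKKO15} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Simplicity of heads and socles of tensor products}, Compos. Math. \textbf{151} (2015).

\bibitem[KKKO18]{KKKO18} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Monoidal categorification of cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[KK19]{KK19} M. Kashiwara and M. Kim, \emph{Laurent phenomenon and simple modules of quiver Hecke algebras}, Compos. Math. \textbf{155} (2019).

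\bibitem[KK]{KK} M. Kashiwara and M. Kim, \emph{Exchange matrices of I-boxes}, arXiv preprint (2024), version of November 26, 2025.

\bibitem[KKOP20]{KKOP20} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Monoidal categorification and quantum affine algebras}, Compos. Math. \textbf{156} (2020).

\bibitem[KKOP21]{KKOP21} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Localizations for quiver Hecke algebras}, Pure Appl. Math. Q. \textbf{17} (2021).

\bibitem[KKOP23]{KKOP23} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Localizations for quiver Hecke algebras II}, Proc. Lond. Math. Soc. \textbf{127} (2023).

\bibitem[KKOP24a]{KKOP24a} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Monoidal categorification and quantum affine algebras II}, Invent. Math. \textbf{236} (2024).

\bibitem[KKOP24b]{KKOP24b} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Laurent family of simple modules over quiver Hecke algebras}, Compos. Math. \textbf{160} (2024).

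\bibitem[KP]{KP} M. Kashiwara and E. Park, \emph{Affinizations and R-matrices for quiver Hecke algebras}, J. Eur. Math. Soc. \textbf{20} (2018).

\bibitem[Po]{Po} \emph{Pointed bases for infinite rank cluster algebras and monoidal categorifications}, arXiv:2612.22945.

\bibitem[Qin]{Qin} F. Qin, \emph{Analogs of dual canonical bases for cluster algebras from Lie theory}, arXiv preprint (2024).

\bibitem[Sa]{Sa} H. Sakamoto, \emph{Monoidal analog of cluster-tilting theory and monoidal reachability of acyclic cluster algebras}, arXiv:2611.34918.

\end{thebibliography}

\end{document}
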